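# A Kernel Hierarchy for Dynamic Facility Location in Planar Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider facility location with arbitrary opening costs in an edge-weighted planar graph whose clients, facilities and edges all change over time. For all fixed $\varepsilon,\delta>0$, we implicitly maintain a $(1+\varepsilon)$-approximate solution in $O(n^\delta)$ expected amortized time per update. Its approximate cost is available in constant time, and whether a given facility is open can be determined in $O(n^\delta)$ expected time. The main tool is a vertex sparsifier for facility location. A planar instance attached to its surroundings through $k$ vertices can be replaced by one with $\tilde O(k)$ vertices, at a loss of a factor $1+\varepsilon$.

## 1 Introduction

In the *facility location problem* on a graph, the input is an undirected graph with nonnegative edge lengths, together with a *demand* $w_v$ and an *opening cost* $f_v$ for every vertex $v$. Vertices of positive demand are *clients*, and vertices of finite opening cost are *facilities*. With $d$ the shortest-path metric, we seek a set $S$ of facilities minimizing $\operatorname{cost}(S)=\sum_{i\in S}f_i+\sum_v w_v\,d(v,S)$. The minimum is denoted by $\mathrm{OPT}$.

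The problem models the placement of depots or servers in a network. In general graphs it has no polynomial-time approximation scheme unless P = NP [23]. Planar graphs, the usual model of road networks, do admit one [14].

Two kinds of change have been studied, mostly separately. In one, clients arrive and leave in a fixed metric [5, 6, 12, 22, 24]. In the other, the clients stay and the metric evolves [3, 18]. We allow both.

Formally, we start from $n$ isolated vertices without demand. An *update* inserts or deletes an edge, or changes the demand or opening cost of a vertex. The graph stays simple and planar, and all finite numbers are nonnegative integers bounded by a polynomial in $n$. A *cost query* asks for the approximate optimum. A *membership query* asks whether a given facility is open.

**Our contribution.** We give an approximation scheme for this problem with subpolynomial update time.

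**Theorem 1.1.** *For all fixed $\varepsilon,\delta>0$, there is a randomized data structure for dynamic facility location in planar graphs that implicitly maintains a set $S$ of facilities, and a number $\tilde z$, with*
$$\operatorname{cost}(S)\le\tilde z\le(1+\varepsilon)\,\mathrm{OPT}.$$
*Initialization takes $O(n^{1+\delta})$ expected time, and an update takes $O(n^\delta)$ expected amortized time. A cost query returns $\tilde z$ in constant time, and a membership query takes $O(n^\delta)$ expected time. The approximation guarantee always holds. The time bounds assume that the sequence of operations is independent of the random choices.*

The hidden constants are very large but computable, so letting $\delta$ tend to zero slowly gives update time $n^{o(1)}$.

The solution has to be implicit. Take a star with $k$ edges of length 2, whose leaves have demand 1 and opening cost 3. Join its center to a free facility by an edge of length 0. Opening $m\ge1$ leaves costs $2k+m$ with this edge and $4k-m$ without it. For $\varepsilon=1/10$, every insertion or deletion of the edge therefore changes at least $k/2$ facilities.

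**Comparison with prior work.** Our starting point is the work of Goranci, Henzinger and Leniowski [22]. They maintain an $O(1)$-approximation under client updates in a fixed metric of bounded doubling dimension, deterministically and in polylogarithmic worst-case time. Later algorithms achieve constant or logarithmic ratios in general metrics [6, 12, 24] and in high-dimensional Euclidean space [5]. None of them lets the distances between existing points change. Evolving metrics are treated in [3, 18], but offline and with switching costs. Planar and doubling metrics are incomparable classes, and our time bound is weaker than that of [22]. In exchange, the ratio is $1+\varepsilon$ and one update may alter all distances.

In static planar graphs, local search is an approximation scheme for uniform opening costs [13]. For arbitrary costs, Cohen-Addad, Pilipczuk and Pilipczuk [14] gave a scheme running in time $n^{2^{O(\varepsilon^{-2}\log(1/\varepsilon))}}$. Inserting an instance into our data structure and querying every vertex solves this problem in $n^{1+o(1)}$ expected time.

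With one client and one free facility, our problem is that of maintaining distances in a dynamic planar graph. For $(1+\varepsilon)$-approximate distances, Filtser, Goranci, Patel and Probst Gutenberg [19] improved the update time from $\tilde O(\sqrt n)$ [2] to $n^{o(1)}$. Exact distances require polynomial time under the APSP conjecture [1]. Theorem 1.1 extends subpolynomial time from this special case to the full NP-hard problem.

Korhonen, Nadara, Pilipczuk and Sokołowski [26] obtained subpolynomial dynamic schemes on planar graphs for weighted independent set and bounded-degree weighted dominating set. The constraints in those problems involve only neighboring vertices. To our knowledge, no earlier algorithm maintains a $(1+\varepsilon)$-approximation for planar facility location under edge updates in sublinear time.

**Technical contribution.** We replace a piece of the graph by a *kernel*, whose size is nearly linear in the boundary of the piece. A piece may open far more facilities than it has boundary vertices, and which ones it opens depends on the outside. Coresets for a bounded number of centers therefore do not suffice. The construction has four parts.

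1. *Forced exits.* Using the radii of Mettu and Plaxton [27], we add free facilities that do not change the optimum. This gives every vertex a distance scale that is valid whatever happens outside the piece. A shifting argument, in the spirit of [4, 14], then separates the scales.

2. *Forests of hubs.* At one scale, after ignoring a small fraction of the demand, all relevant distances are realized through hubs arranged in a forest of constant depth. This combines shortcut partitions [9], weak reachability as used in [7, 16], and the treedepth argument of Dvořák and Sereni [17].

3. *Scaled representatives.* We replace many similar subtrees of the forest by one, multiplying both its demands and its opening costs. A few subtrees are kept unscaled to serve the outside. The result is again a facility location instance in the same graph, so the distance-approximating minors of Chang and Conroy [8] can shrink it.

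4. *Divisions that respect kernels.* We alternate division and sparsification, as is done statically in [8, 10]. Our divisions split each kernel of the previous round among few pieces in expectation. An update then needs to undo only a small part of the hierarchy.

Section 2 builds the hierarchy, and Section 3 maintains it under updates. Section 4 applies it recursively with periodic rebuilding, as in [11, 26]. Omitted proofs are in the appendices.

## 2 Preprocessing phase

We use slightly more general instances. Opening costs are positive, every vertex $v$ has an *exit* of finite length $e_v\ge0$, and there is an *offset* $z\ge0$. An exit acts as a free facility at distance $e_v$ from $v$. Thus
$$\gamma_S(v)=\min\Big\{d(v,S),\ \min_u\big(d(v,u)+e_u\big)\Big\},\qquad \operatorname{cost}(S)=z+f(S)+\sum_v w_v\gamma_S(v).$$

Until Section 4.1, graphs are planar, with $O(n)$ vertices and maximum degree at most 3. Demands are integers. All finite numbers are *polynomially bounded*: they are multiples of $1/U$ and at most $U$, for a power of two $U=n^{O(1)}$.

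We write $\operatorname{poly}(\cdot)$ for a polynomial whose degree is an absolute constant, and the constant in $O(\varepsilon)$ is also absolute. Other hidden constants, including the power of $\log n$ in $\tilde O$, may depend on the fixed parameters. We assume that $n$ exceeds a suitable constant, and write $(a)_+=\max\{a,0\}$.

**Pieces and simulation.** A *piece* $P$ is a connected induced subinstance. Its *boundary* $B$ consists of its vertices incident to edges leaving it. Within a piece, $d$ and $\gamma_S$ use only its own edges and exits. The outside is described by labels $y:B\to[0,\infty)$, and we put
$$\gamma_{S,y}(v)=\min\Big\{\gamma_S(v),\ \min_{b\in B}\big(d(v,b)+y_b\big)\Big\},\qquad \operatorname{cost}_P(S,y)=z_P+f(S)+\sum_{v\in P}w_v\gamma_{S,y}(v).$$
A piece cut from an instance has $z_P=0$. When we substitute another piece for it, the new offset is added to that of the instance.

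Let $P$ and $P'$ have the same boundary, and let $\alpha\ge1$. We say that $P$ *$\alpha$-simulates* $P'$ if $d_P\le\alpha d_{P'}$ on $B\times B$ and, for every facility set $S'$ of $P'$ and every $y$, there is a facility set $S$ of $P$ with
$$\gamma^P_S(b)\le\alpha\,\gamma^{P'}_{S'}(b)\ \text{ for all }b\in B,\qquad \operatorname{cost}_P(S,y)\le\alpha\operatorname{cost}_{P'}(S',y).$$
The pieces are *$\alpha$-equivalent* if each $\alpha$-simulates the other. Simulations compose, and their factors multiply. In all our simulations, $S$ is computed deterministically in time $\tilde O(\operatorname{poly}(|P|+|P'|))$.

**Forced exits.** Suppose that $P$ contains a client. For every facility $i$, define $\rho_i>0$ by
$$\sum_{c\in P}w_c\big(\rho_i-d(c,i)\big)_+=f_i,$$
and let $a_i$ be the power of two in $[2\rho_i,4\rho_i)$. Let $P^+$ be obtained by replacing each $e_i$ with $\min\{e_i,a_i\}$. If there are no clients, let $P^+=P$.

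In $P^+$, the *scale* of a vertex is $s(v)=\min\{d(v,B),\gamma_\emptyset(v)\}$. This function is 1-Lipschitz. Put $Z=\sum_v w_vs(v)$.

**Lemma 2.1.** *In $P^+$, for all $S$ and $y$:*

*(a) $Z\le5\operatorname{cost}_{P^+}(S,y)$.*

*(b) If $\gamma_{S,y}(i)\ge a_i$, then adding $i$ to $S$ does not increase $\operatorname{cost}_{P^+}(S,y)$.*

Part (a) allows additive errors of $O(\varepsilon)Z$. Part (b) will let us remove the new exits in Section 3. We can now state the sparsification result.

**Theorem 2.2.** *Fix $\varepsilon>0$. For every piece $P$, we can compute in time $\tilde O(\operatorname{poly}(|P|))$ a kernel $K(P)$ that is $(1+\varepsilon)$-equivalent to $P^+$ and has $\tilde O(|B|)$ vertices. It is connected, or empty if $B=\emptyset$, and its numbers are polynomially bounded. Replacing $P$ by $K(P)$ preserves planarity and the degree bound.*

We prove this with factor $1+O(\varepsilon)$, assuming that $1/\varepsilon\ge32$ is a power of two.

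First contract the edges of length zero in $P^+$. A merged vertex gets the sum of the demands and the minimum of the opening costs, exit lengths and boundary labels. This loses nothing, and we restore the degree bound at the end.

**Bands of scales.** A vertex $v$ is *free* if $s(v)=\gamma_\emptyset(v)$. Otherwise it is *anchored* at a nearest boundary vertex. To *discard* a client $c$, we delete its demand if it is free, and move the demand to its anchor otherwise. This changes every cost by at most $w_cs(c)$.

For an integer shift $0\le a<1/\varepsilon$ and $j\in\mathbb Z$, define
$$\tau_j=\varepsilon^{-2(a+j/\varepsilon)},\qquad \sigma_j=\varepsilon\tau_j,\qquad R_j=\tau_{j+1}/\varepsilon,\qquad M=R_j/\sigma_j.$$
The integer $M$ depends only on $\varepsilon$. *Band $j$* consists of the facilities and clients
$$F_j=\{i:\tau_j\le s(i)<\tau_{j+1}\},\qquad C_j=\{c:\tau_j/\varepsilon\le s(c)<\varepsilon\tau_{j+1}\}.$$
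Only $O(\log n)$ bands are nonempty.

A client of positive scale misses all the sets $C_j$ for exactly one shift. We choose the best shift and discard all clients outside $B\cup\bigcup_jC_j$, at a total error of at most $\varepsilon Z$. Let $W_j$ be the demand of $C_j$ at this point. Then
$$\sum_j\sigma_jW_j\le\sum_j\tau_jW_j\le\varepsilon Z.\tag{1}$$

**Hubs.** Fix a band and drop its index. Its facilities and clients are called *items*, and a vertex that is both counts as two items. Every hub below is located at a vertex, from which its distances are measured.

**Lemma 2.3.** *There is a constant $t=t(M)$ with the following property. In time $\tilde O(\operatorname{poly}(|P|))$, we can remove clients of total demand at most $W/M$ from $C$, and give a set $H(v)$ of hubs to every remaining item and every boundary vertex, such that:*

*(a) If $u$ and $v$ come from two different sets among $B,F,C$ and $d(u,v)\le R$, then some $h\in H(u)\cap H(v)$ satisfies $d(u,h)+d(h,v)\le d(u,v)+\sigma$.*

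*(b) Some hubs are designated top hubs. These include $H(b)$ for all $b\in B$, and there are none if $B=\emptyset$. The other hubs form a rooted forest of depth at most $t$.*

*(c) The items and the trees are partitioned into $O(|B|+1)$ branches. Each branch $Q$ has a set $N_Q$ of at most $t$ top hubs. For every item $v\in Q$, the top hubs in $H(v)$ lie in $N_Q$, and the others lie on one root path of a tree of $Q$.*

We discard the removed clients, and from now on $C_j$ denotes those that remain. This adds an error of at most $\sum_jR_jW_j/M\le\varepsilon Z$. Call the resulting piece $P_1$. Its costs differ from those of $P^+$ by at most $2\varepsilon Z$. By Lemma 2.1(a), the two pieces are $(1+O(\varepsilon))$-equivalent, and
$$Z\le10\operatorname{cost}_{P_1}(S,y)\quad\text{for all }S,y.\tag{2}$$

Next we color the anchored clients of each band. For such a client $c$, take the hub $h$ that Lemma 2.3(a) provides for $c$ and its anchor. It is a top hub. The *color* of $c$ is a fixed boundary vertex $b$ nearest to $h$. Then $d(c,b)\le s(c)+\sigma\le2s(c)$, and each branch uses at most $t$ colors.

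**Compressing a branch.** Let $\Lambda=\{0,1,\dots,2M,\infty\}$. For an item $v$, let $p_v(h)=\lceil d(v,h)/\sigma\rceil$ if $h\in H(v)$ and this number is at most $2M$. Otherwise let $p_v(h)=\infty$. For $S\subseteq F$, write $p_S(h)=\min_{i\in S}p_i(h)$. Given labels $x_h\in\Lambda$ on the hubs, the rounded cost of a client is
$$m_c(x)=\min\Big\{M,\ \lceil\gamma_\emptyset(c)/\sigma\rceil,\ \min_h\big(p_c(h)+x_h\big)\Big\}.$$

The *table* of a branch $Q$ has an entry $T_Q(x,q)$ for all $x,q:N_Q\to\Lambda$. This entry is the minimum of
$$f(S)+\sigma\sum_{c\in Q}w_cm_c(x)$$
over facility sets $S\subseteq Q$ and extensions of $x$ to the trees of $Q$, subject to
$$p_S(h)\le q_h\ \text{ for }h\in N_Q,\qquad p_S(h)\le x_h\ \text{ for }h\text{ in the trees of }Q.$$
On $N_Q$, the vector $x$ describes the service offered to the branch, and $q$ describes the service required from it.

**Lemma 2.4.** *Let $Q$ be a branch of total demand $W_Q$. In time $\tilde O(\operatorname{poly}(|P|))$, we can remove all but $O(1)$ of its items, and multiply the demand or opening cost of each remaining item by a polynomially bounded positive integer, such that:*

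- *the total demand does not increase;*
- *the same table entries are finite, and each changes by at most $\sigma W_Q$;*
- *the absolute changes in the demands of the colors sum to at most $W_Q/M$.*

*An optimal solution for any entry, before or after compression, can be found in the same time.*

**The reduced piece.** Compress every branch. Keep the facilities on $B$, and remove the other facilities of scale zero, which have exits of length zero.

Let $W_{j,b}$ be the demand of color $b$ in band $j$ before compression. We *correct* the compressed demands to match it. If color $b$ now has too much demand, we lower the demands of its clients. If it has too little, we put the difference on $b$ itself. Call the result $P_2$.

**Lemma 2.5.** *The pieces $P_1$ and $P_2$ are $(1+O(\varepsilon))$-equivalent.*

*Proof.* Let $X$ be either piece and $Y$ the other. They have the same graph and exits. Let $\hat w^X$ be the demands that define the tables $T_Q^X$. For $P_2$, these are the demands after compression and before correction. In both cases their total in band $j$ is at most $W_j$.

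*Step 1: splitting the connection cost.* For a 1-Lipschitz function $\varphi$ with $0\le\varphi\le\gamma_\emptyset$, define
$$\Psi_X(\varphi)=\sum_{b\in B}w_b^{P_1}\varphi(b)+\sum_j\sum_{b\in B}W_{j,b}\big(\varphi(b)-R_j\big)_++\sum_j\sum_{c\in C_j}\hat w_c^X\min\{\varphi(c),R_j\}.$$
We claim that
$$\sum_v w_v^X\varphi(v)=(1\pm O(\varepsilon))\Psi_X(\varphi)\pm O(\varepsilon)Z.\tag{3}$$

A free client $c\in C_j$ has $\varphi(c)\le s(c)<R_j$. If $c$ has color $b$, then $|\varphi(c)-\varphi(b)|\le2\varepsilon^2R_j$. The numbers $(\varphi(c)-R_j)_+$ and $(\varphi(b)-R_j)_+$ both vanish unless $\varphi(c)\ge R_j/2$, so they differ by at most $\varepsilon\varphi(c)$. Hence
$$\varphi(c)=(1\pm2\varepsilon)\Big(\min\{\varphi(c),R_j\}+\big(\varphi(b)-R_j\big)_+\Big).$$
The same identity holds exactly for demand that the correction puts on $b$. In the sum, the coefficient of $(\varphi(b)-R_j)_+$ is therefore $W_{j,b}$. The correction alters at most $W_j/M$ units of demand, so it changes the truncated terms by at most $\sigma_jW_j$. Now (1) gives (3).

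*Step 2: the new solution.* Given $S$ in $X$ and labels $y$, put $\gamma=\gamma_{S,y}$ and $S_j=S\cap F_j$. Label each hub of band $j$ with $x_h=p_{S_j}(h)$. For a top hub, lower the label to $\min_{b\in B}\lceil(d(h,b)+\gamma(b))/\sigma_j\rceil$ if this is smaller and at most $2M$. Let $q^Q$ be the restriction of $p_{S\cap Q}$ to $N_Q$. Summing over the branches of the band,
$$\sum_QT_Q^X(x,q^Q)\le f^X(S_j)+\sigma_j\sum_{c\in C_j}\hat w_c^Xm_c(x).\tag{4}$$

In particular, the entries $T_Q^Y(x,q^Q)$ are finite. Take an optimal solution for each of them. Let $S^*$ be the union of their facility sets with $S\cap B$, and let $x^*$ be the resulting labels. At every top hub of band $j$,
$$x_h^*=x_h,\qquad p_{S^*\cap F_j}(h)\le p_{S_j}(h).\tag{5}$$

*Step 3: the boundary.* Put $\alpha=1+3\varepsilon$. We show that $\gamma_{S^*}(b)\le\alpha d(b,i)$ for all $b\in B$ and $i\in S$. If $s(i)=0$, then $i\in S^*$ or $i$ has an exit of length zero. So let $i\in F_j$, and note that $d(b,i)\ge s(i)\ge\tau_j$.

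If $d(b,i)\le R_j$, the common hub of $b$ and $i$ from Lemma 2.3(a) is a top hub. By (5),
$$\gamma_{S^*}(b)\le d(b,i)+2\sigma_j\le(1+2\varepsilon)d(b,i).$$

If $d(b,i)>R_j$, then $s(i)<\varepsilon d(b,i)$. When $i$ is free, $\gamma_{S^*}(b)\le d(b,i)+s(i)$. Otherwise the previous case applies to the anchor of $i$, giving $\gamma_{S^*}(b)\le d(b,i)+(2+2\varepsilon)s(i)$. Both bounds are at most $\alpha d(b,i)$.

Thus $\gamma_{S^*}\le\alpha\gamma_S$ on $B$, as simulation requires. It follows that $\varphi=\gamma_{S^*,y}/\alpha$ satisfies $\varphi\le\gamma$ on $B$.

*Step 4: the rounded cost of $S$.* Fix $c\in C_j$ and let $g=\gamma_{S_j,\gamma|_B}$. Going through an exit or an anchor shows that $g(v)\le\gamma(v)+2s(v)$ for every $v$. We claim that
$$g(c)\le(1+4\varepsilon)\gamma(c)+2\tau_j.$$
This is immediate unless $\gamma(c)=d(c,i)$ for some $i\in S\setminus F_j$. If $s(i)<\tau_j$, then $g(c)\le d(c,i)+g(i)\le\gamma(c)+2\tau_j$. If $s(i)\ge\tau_{j+1}$, then $\gamma(c)\ge\tau_{j+1}-s(c)\ge s(c)/(2\varepsilon)$, so $g(c)\le(1+4\varepsilon)\gamma(c)$.

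If $g(c)<R_j$, it is attained by an exit, a facility of $S_j$ or a boundary vertex. In the last two cases, Lemma 2.3(a) supplies a hub, and the detour and two roundings add at most $3\sigma_j$. Since also $\sigma_jm_c(x)\le R_j$, we obtain
$$\sigma_jm_c(x)\le\min\{g(c),R_j\}+3\sigma_j\le(1+4\varepsilon)\min\{\gamma(c),R_j\}+5\tau_j.\tag{6}$$

*Step 5: the cost of $S^*$.* Every hub of band $j$ satisfies $\varphi(h)\le\sigma_jx_h^*$. For a hub in the forest, this follows from the table constraints. For a top hub, it follows from (5) if the label came from $S_j$, and from $\varphi\le\gamma$ on $B$ otherwise. Hence $\min\{\varphi(c),R_j\}\le\sigma_jm_c(x^*)$ for $c\in C_j$, and
$$f^Y(S^*\cap F_j)+\sum_{c\in C_j}\hat w_c^Y\min\{\varphi(c),R_j\}\le\sum_QT_Q^Y(x,q^Q)\le\sum_QT_Q^X(x,q^Q)+\sigma_jW_j.$$

The first two sums in $\Psi$ are the same for $X$ and $Y$, and are monotone in the boundary values. Using (4), (6) and (1), we get
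$$f^Y(S^*)+\Psi_Y(\varphi)\le f^X(S)+(1+4\varepsilon)\Psi_X(\gamma)+6\varepsilon Z.$$
Applying (3) on both sides gives
$$\operatorname{cost}_Y(S^*,y)\le(1+O(\varepsilon))\operatorname{cost}_X(S,y)+O(\varepsilon)Z.$$
One of $X,Y$ is $P_1$, so (2) absorbs the last term into that side. ∎

**Shrinking the graph.** We use the following result of Chang and Conroy [8, Theorem 1.3]. Given a planar graph with $N$ vertices, lengths in $[1,\Phi]$ and $k$ terminals, one can compute a weighted minor that contains the terminals and multiplies each distance between them by a factor in $[1,1+\varepsilon]$. Its size is $k\operatorname{poly}(\log N,\log\Phi,1/\varepsilon)$, and the time is $N\operatorname{poly}(\log N,\log\Phi,1/\varepsilon)$.

*Proof of Theorem 2.2.* Suppose first that $B=\emptyset$. The proof of Lemma 2.5 also works with $X=Y=P_1$. There are no top hubs, so $S^*$ does not depend on $S$. It is therefore a $(1+O(\varepsilon))$-approximate solution of $P^+$. Let $K(P)$ be empty, with offset $\operatorname{cost}_{P^+}(S^*)$.

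Otherwise, the terminals are the boundary vertices, clients and facilities of $P_2$. There are $O(|B|\log n)$ of them. Compute the minor and keep only its shortest paths between terminals. Round its lengths up to a polynomially finer grid, which costs another factor $1+\varepsilon$.

Each terminal $v$ keeps its demand and opening cost, and receives the exit length $\gamma_\emptyset(v)$ measured in $P_2$. All other vertices get no demand, no facility, and the largest of these exit lengths. At every terminal, $\gamma_S$ and $\gamma_{S,y}$ change by a factor in $[1,1+O(\varepsilon)]$. So the minor is $(1+O(\varepsilon))$-equivalent to $P_2$, and hence to $P^+$.

It remains to restore the degree bound. Each vertex of the minor corresponds to a connected branch set in the uncontracted piece. Take a spanning tree of each branch set and give its edges length zero. For each edge of the minor, take one edge between the two branch sets and give it that length. Mark the ends of these edges, the boundary vertices, and one vertex per branch set to carry its data. Repeatedly delete unmarked leaves and suppress unmarked vertices of degree two.

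The result $K(P)$ has the distances of the minor and $\tilde O(|B|)$ vertices. It arises from $P$ by deleting edges and by deleting or suppressing vertices outside $B$. These operations preserve planarity and the degree bound. ∎

**Division into pieces.** An ordinary planar division may scatter a small connected subgraph over many pieces. The next lemma prevents this for a prescribed family of subgraphs.

**Lemma 2.6.** *Let $r\ge2$ be an integer, and consider an $N$-vertex graph with a family of vertex-disjoint subtrees of at most $r$ vertices each. In time $\tilde O(Nr)$, we can sample a partition into pieces such that:*

- *each piece has $O(r^2)$ vertices and $O(r\log n)$ leaving edges;*
- *there are $O((N/r)\log n)$ edges between pieces;*
- *each given subtree meets $O(\log n)$ pieces in expectation.*

*The first two properties always hold.*

**Hierarchy of kernels.** Let $r=\lceil n^\theta\rceil$, for a constant $\theta>0$ chosen in Section 4. Starting from an instance $I_0$, we obtain $I_{i+1}$ from $I_i$ as follows.

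1. If $i\ge1$, split a spanning tree of each kernel in $I_i$ into $\tilde O(1)$ subtrees of at most $r$ vertices.
2. Apply Lemma 2.6 to these subtrees. The resulting pieces have *level* $i$.
3. Replace every piece by its kernel, keeping the edges between pieces.

Step 1 is possible because every kernel has $\tilde O(r)$ vertices and degree at most 3. We have $|I_{i+1}|=\tilde O(|I_i|/r)$, so $I_L$ has no vertices for $L=\lceil1/\theta\rceil+1$.

The *parents* of a level-$i$ piece $P$ are the level-$(i+1)$ pieces that meet $K(P)$. The *ancestors* of a vertex of $I_0$ are its level-0 piece and all pieces reachable from it through parents.

**Lemma 2.7.** *The hierarchy can be built in time $\tilde O(|I_0|\operatorname{poly}(r))$. Every vertex has $\tilde O(1)$ ancestors in expectation.*

*Proof.* The time bound follows from Theorem 2.2 and Lemma 2.6. Conditioned on levels $0,\dots,i$, each level-$i$ piece has $\tilde O(1)$ parents in expectation. The number of levels is constant. ∎

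## 3 Processing updates

An *elementary update* inserts or deletes an edge or an isolated vertex, or changes the data of one vertex. It must preserve planarity and the degree bound. We now use a fixed hierarchy to maintain a small instance that approximates the current one.

**Expanded pieces.** Every piece is either *collapsed* or *expanded*, and initially all are collapsed. Before an elementary update, we expand all ancestors of the vertices involved. Vertices inserted after preprocessing have no ancestors.

Let $J_0$ be the current instance. Let $J_{i+1}$ be obtained from $J_i$ by replacing every collapsed level-$i$ piece by its kernel. We call $J_L$ the *sparsifier*. Initially it has no vertices.

**Lemma 3.1.** *The instances $J_i$ are well defined, planar and of maximum degree at most 3. Apart from changes to the offset, an elementary update that is independent of the hierarchy causes at most $A=\tilde O(r^2)$ elementary updates to the sparsifier in expectation. They are found in time nearly linear in their number.*

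*Proof.* No update has touched a collapsed level-0 piece or an edge leaving it. The parents of an expanded piece are expanded. Hence a collapsed piece of level $i\ge1$ contains only vertices from kernels of collapsed pieces. By induction, it occurs unchanged in $J_i$, with the same leaving edges. Theorem 2.2 gives planarity and the degree bound.

Expand pieces from the highest level downward. When it is the turn of $P$, all its parents are expanded, so $K(P)$ occurs unchanged in the sparsifier. Replacing it by $P$ takes $\tilde O(r^2)$ elementary updates. We perform the deletions first, so every intermediate graph is admissible. Afterward, the vertices involved in the original update belong to the sparsifier, and we apply that update there. Lemma 2.7 bounds the expected total. ∎

**Labelled solutions.** To recover a solution locally, we store distance estimates with it. Consider a facility set $S$ and labels $y_v\ge0$ on all vertices. A vertex $v$ is a *sink* if $v\in S$ or $y_v\ge e_v$. An edge of length $\ell$ *descends* from $u$ to $v$ if $y_u\ge\ell+y_v$.

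The pair $(S,y)$ is a *labelled solution* if every vertex has a descending path to a sink. Its *value* is $z+f(S)+\sum_v w_vy_v$. A labelled solution satisfies $y\ge\gamma_S$, and $(S,\gamma_S)$ is one. So its value is at least $\operatorname{cost}(S)$, and the minimum value is $\mathrm{OPT}$.

The next lemma shows that errors do not accumulate over the pieces of one level.

**Lemma 3.2.** *Replace any number of disjoint pieces of an instance by pieces that $\alpha$-simulate them. Then a labelled solution $(S',y)$ of the old instance yields one of the new instance with at most $\alpha^2$ times its value, as follows.*

- *Outside the pieces, keep the facilities and multiply the labels by $\alpha$.*
- *In each piece, apply the simulation to the old facilities and boundary labels. Use the resulting set $S$, with labels $\gamma_{S,\alpha y}$.*

**Lemma 3.3.** *Suppose that some disjoint pieces $P$ have been replaced by $P^+$. A labelled solution of the resulting instance can be turned into one of the original instance without increasing its value. The change is computed separately inside each piece.*

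*Proof.* Fix the boundary labels $y$. In each piece, add facilities $i$ with $\gamma_{S,y}(i)\ge a_i$, one at a time, until there are none. By Lemma 2.1(b), this is a 1-simulation of $P^+$ by itself. Apply Lemma 3.2. Every such facility $i$ of the piece now has a label below $a_i$, so no vertex is a sink because of a forced exit. These exits can therefore be removed. ∎

We can now bound the error of the sparsifier. Let $\alpha$ be the equivalence factor of the kernels.

**Theorem 3.4.** *At all times, $\mathrm{OPT}(J_L)\le\alpha^{2L}\mathrm{OPT}(J_0)$. Every labelled solution of $J_L$ determines one of $J_0$ with at most $\alpha^{2L}$ times its value. For a vertex with $k$ ancestors, its membership and label in this solution can be computed in time $\tilde O((k+1)\operatorname{poly}(r))$, from those of $\tilde O(kr+1)$ vertices of $J_L$. Which vertices are needed does not depend on the solution.*

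*Proof.* The kernel $K(P)$ $\alpha$-simulates $P^+$, which 1-simulates $P$. Lemma 3.2 gives $\mathrm{OPT}(J_{i+1})\le\alpha^2\mathrm{OPT}(J_i)$. In the other direction, we replace each kernel by $P^+$ using Lemma 3.2, and then by $P$ using Lemma 3.3. This loses a factor $\alpha^2$ per level.

The solution of $J_i$ on a collapsed level-$i$ piece $P$ depends only on the solution of $J_{i+1}$ on $K(P)$. Each vertex of $K(P)$ lies either in a collapsed parent of $P$ or in $J_L$. In the latter case, its membership is the same as in $J_L$, and its label is multiplied by a known power of $\alpha$. It therefore suffices to process the collapsed ancestors once each, from the top down. ∎

## 4 Data structure

The sparsifier grows with the number of updates. We keep it small by rebuilding, and solve it recursively.

Let $n_0=O(n)$ bound the number of vertices. Put $Y=n^{\delta/2}$, $n_{k+1}=n_k/Y$ and $m_k=\lfloor n_{k+1}/(2A)\rfloor$. The data structure has *stages* $0,\dots,D$, where $D$ is the first index with $m_D=0$. Thus $D\le\lceil2/\delta\rceil+1$.

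Stage $k$ stores an instance with at most $n_k$ vertices, a hierarchy and its sparsifier. Stage 0 holds the input. Stage $k+1$ holds the sparsifier of stage $k$, whose offset is stored separately. All stages start empty.

To *rebuild* a stage, we construct a fresh hierarchy for its current instance and reset all later stages to empty. Stage $D$ is rebuilt after every update it receives. A stage $k<D$ divides its updates into *windows* of length $m_k$, and is rebuilt in two cases:

1. A window ends.
2. The number of updates passed to stage $k+1$ since the last rebuild would exceed $n_{k+1}$. We call this an *overflow*, and apply the current update directly before rebuilding.

The second rule enforces the size bounds. Kernels are nested to depth at most $L(D+1)$, so all numbers remain polynomially bounded.

**Lemma 4.1.** *For sufficiently small $\theta=\theta(\delta)$, an elementary update takes $O(n^\delta)$ expected amortized time.*

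*Proof.* Fix the sequence of updates that a stage $k<D$ receives between two resets. It is determined by the input and the earlier stages, so it is independent of the random choices of stage $k$ and all later stages.

Consider the first $m\le m_k$ updates of a window. Call the lifetime of a hierarchy within the window an *attempt*. Conditioned on the past, an attempt passes on at most $mA$ updates in expectation, even if it is never interrupted. By Markov's inequality, it overflows with probability at most
$$mA/n_{k+1}\le m/(2m_k)\le1/2.$$
So in expectation there are at most two attempts, $m/m_k$ overflows, and $2mA$ updates passed on.

A rebuild costs $\tilde O(n_k\operatorname{poly}(r))$, including the work spent detecting an overflow. Moreover, $n_k/m_k\le4AY$. The expected amortized time $t_k$ of an update to stage $k$ therefore satisfies
$$t_k\le\tilde O(Y\operatorname{poly}(r))+2A\,t_{k+1}.$$
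Since $n_D<2AY$, we also have $t_D=\tilde O(Y\operatorname{poly}(r))$. Hence $t_0=O(Yr^{c(D+1)})$ for an absolute constant $c$. Choose $\theta$ with $c\theta(\lceil2/\delta\rceil+2)\le\delta/2$. ∎

**Handling queries.** The sparsifier of stage $D$ has no vertices. Let $z$ be the sum of the offsets of all sparsifiers, and put $\beta=\alpha^{2L(D+1)}$. Applying Theorem 3.4 at every stage shows that $z\le\beta\,\mathrm{OPT}$. It also defines a labelled solution $(S,y)$ of the input with value at most $\beta z$.

The bounds on $L$ and $D$ depend only on $\delta$. We can therefore fix the kernel accuracy so that $\beta^2\le1+\varepsilon$. A cost query returns $\tilde z=\beta z$.

A membership query uses the last part of Theorem 3.4 recursively. At any stage, the number of ancestors of the queried vertex is at most the sum of this number over all attempts of the current window. Its expectation is thus $\tilde O(1)$. In expectation, the query costs $\tilde O(\operatorname{poly}(r))$ time and $\tilde O(r)$ queries to the next stage. These queries are independent of the choices of the later stages. The total is $O(n^\delta)$, by the same choice of $\theta$.

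### 4.1 Arbitrary planar graphs

It remains to reduce the problem of Section 1 to elementary updates.

Holm and Rotenberg [25] deterministically maintain an embedding of a dynamic planar graph in $O(\log^3n)$ amortized time per update. Starting from an empty graph, they perform $O(\log n)$ amortized *flips* per insertion. A flip moves or reverses a contiguous run of edges at one or two vertices, and may mirror the subgraph attached by those edges.

Replace each vertex by a cycle of zero-length edges. The cycle has one vertex per incident edge, in the order of the embedding, and three further vertices, one of which carries the demand and opening cost. The resulting graph is planar and has maximum degree at most 3. Reversing an entire cyclic order leaves its cycle unchanged. Each update or flip therefore takes $O(1)$ elementary updates, with deletions performed first.

A facility of cost zero is always open and is represented by an exit of length zero. All other exits get length $E=10n^2U^2$, where $U$ bounds the input numbers. A feasible instance has $\mathrm{OPT}\le2n^2U^2$, so for $\varepsilon\le1$ no client uses these long exits in our solution. An infeasible instance has $\tilde z\ge E$, and we then report $\infty$.

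Running the construction with $\delta/2$ in place of $\delta$ absorbs the logarithmic factors. This proves Theorem 1.1. ∎

## A Missing proofs from Section 2

### A.1 Forced exits

*Proof of Lemma 2.1.* (a) A client served through an exit or a boundary label has $s(c)\le\gamma_{S,y}(c)$. A client served by $i\in S$ has
$$s(c)\le d(c,i)+4\rho_i\le5d(c,i)+4\big(\rho_i-d(c,i)\big)_+.$$
Weighted by demand and summed over the clients of $i$, the last terms total at most $4f_i$.

(b) Every client satisfies $\gamma_{S,y}(c)\ge a_i-d(c,i)$. Opening $i$ therefore lowers its distance by at least $2(\rho_i-d(c,i))_+$. The total saving is at least $2f_i$. ∎

### A.2 Hubs

An *elimination forest* of a graph is a rooted forest on its vertices in which every edge joins a vertex to one of its ancestors. In particular, every clique lies on a root path. The following lemma is due to Dvořák and Sereni [17]. We include the construction because we need it as an algorithm.

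**Lemma A.1.** *Let $a\ge2$ be an integer. In a vertex-weighted chordal graph of clique number at most $\omega$, we can delete in polynomial time at most an $(\omega-1)/a$ fraction of the weight, and find an elimination forest of depth at most $a^{\omega-1}$ for the rest. Each tree lies in one component of the original graph.*

*Proof.* The case $\omega=1$ is trivial. Otherwise, take a breadth-first layering of each component. We use two standard properties of chordal graphs. Each layer has clique number at most $\omega-1$. For each component $X$ of the subgraph induced by the layers after layer $i$, the neighbors of $X$ in layer $i$ form a clique.

Delete the lightest residue class of layers modulo $a$, and apply induction to each remaining layer. For each $i$ and $X$ as above, the surviving vertices of the clique lie on a root path. If there are any, attach the trees of layer $i+1$ that lie in $X$ below the deepest one. This gives an elimination forest, and a root path meets fewer than $a$ layers. ∎

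We also use shortcut partitions [9, Theorem 1.2], whose construction runs in polynomial time. For every $\Delta>0$, a connected weighted planar graph can be partitioned into connected *clusters* of diameter at most $\Delta$ with the following property. In the graph obtained by contracting the clusters, the clusters of any $u$ and $v$ are joined by a path of $O(\lceil d(u,v)/\Delta\rceil)$ edges, all of whose clusters meet a shortest $u$–$v$ path.

*Proof of Lemma 2.3.* Take $\Delta=\sigma/2$. The cluster graph is planar. For $d(u,v)\le R$, the path above has at most $k=O(M)$ edges. Every vertex $h$ in one of its clusters satisfies $d(u,h)+d(h,v)\le d(u,v)+\sigma$.

*Bounding the treewidth.* Group the breadth-first layers of the cluster graph into blocks of $4kM$ consecutive layers. Remove the clients in the first and last $k$ layers of each block. For the best shift of the blocks, their demand is at most $W/(2M)$.

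Extend each block by $k$ layers on both sides, and take the disjoint union of the extended blocks. Every cluster has at most two copies. Represent an item by the copy of its cluster in its own block, and a boundary vertex by all copies of its cluster. For each pair in (a), the short path joins two representatives within one extended block.

As in Baker's method [4], we compute a rooted binary tree decomposition of the union, of width $t_0=O(kM)$. Let $\Gamma$ be obtained by making every bag a clique. Order its vertices by the depth of their highest bag. The earlier neighbors of each vertex then form a clique of size at most $t_0$.

*Choosing the hubs.* The hubs are the vertices of $\Gamma$, each located at some vertex of its cluster. Let $\mathcal A(u)$ be the set of hubs reachable from $u$ in at most $k$ steps, each going to an earlier neighbor. Its size is at most $(t_0+1)^k$. Let $H(v)$ be the union of $\mathcal A(u)$ over the representatives $u$ of $v$.

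To prove (a), consider the short path between the two representatives. Take a path in $\Gamma$ with the same ends that uses only its vertices and has as few edges as possible. No interior vertex is later than both its neighbors, because those neighbors would be adjacent. So the earliest vertex of this path belongs to both hub sets.

*Forming the branches.* Replace each bag by the union of $\mathcal A(u)$ over its members $u$. For each hub $h$, the set $\{u:h\in\mathcal A(u)\}$ is connected in $\Gamma$, so the bags containing $h$ still form a subtree. Bags now have size at most $t_1=(t_0+1)^{k+1}$, and every set $\mathcal A(u)$ lies in a bag.

For each representative $u$ of a boundary vertex, mark a node whose bag contains $\mathcal A(u)$. Close the marked set under lowest common ancestors, as in [20]. There are then at most $4|B|$ marked nodes. The unmarked nodes form $O(|B|+1)$ components, each adjacent to at most two marked nodes.

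The top hubs are those in marked bags. Each marked node is a branch, with $N_Q$ its bag. Each unmarked component is a branch, with $N_Q$ the union of the adjacent marked bags. Every top hub occurring in a branch lies in $N_Q$, and every other hub occurs in only one branch. Assign each item $v$ to a branch with a bag containing $H(v)$.

*Bounding the depth.* Join two non-top hubs if they share a bag. This graph is chordal, has clique number at most $t_1$, and has no edges between branches. Weight a hub by the demand of the clients whose hub sets contain it. The total weight is at most $t_1W$.

Apply Lemma A.1 with $a=2Mt_1^2$. Remove every client whose hub set contains a deleted hub. Their demand is at most $W/(2M)$. Remove the deleted hubs from the hub sets of the facilities.

Property (a) survives, because every pair in it includes a remaining client or a boundary vertex, and these have lost no hubs. The non-top hubs of an item form a clique, so they lie on a root path. This proves (b) and (c). ∎

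### A.3 Compressing a branch

*Proof of Lemma 2.4.* Put the trees of $Q$ under a new root. Attach each item as a leaf below its deepest non-top hub, or below the root if it has none.

The *interface* of a node $u$ consists of $N_Q$ and the hubs that are proper ancestors of $u$. It has at most $2t$ elements. For $x,q$ on the interface, define $T_u(x,q)$ like $T_Q$, using only the items and hubs in the subtree of $u$. The table of the root is $T_Q$. Let $W_u$ be the current demand in the subtree. Opening nothing shows that $0\le T_u(x,\infty)\le RW_u$.

For a child $a$ of $u$, put $\Delta_a(x,q)=T_a(x,q)-T_a(x,\infty)\ge0$. Each finite entry of $q$ must be met by a facility below some child. A hub in the subtree of a child is used only by items in that subtree. So the joint table of the children is
$$\bar T(x,q)=\sum_aT_a(x,\infty)+\min\sum_a\Delta_a(x,q_a),\tag{7}$$
where the minimum ranges over all ways to distribute the finite entries of $q$ among the children.

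At the root, $T_u=\bar T$. If $u$ is a hub $h$, we obtain $T_u$ by minimizing $\bar T$ over the common value $x_h=q_h\in\Lambda$. Tables have constant size, so they and their optimal solutions can be computed by adding one child at a time.

Let $\eta=1/(2t(t+1)M)$. Process the internal nodes bottom-up, performing the following steps at each node $u$.

1. For every pair $(x,q)$, mark the $2t$ children with the smallest values $\Delta_a(x,q)$, or all children if there are fewer. Marked children are kept unchanged.
2. Remove the unmarked children with $W_a=0$.
3. Classify the other unmarked children by the numbers $T_a(x,\infty)/(RW_a)$, for all $x$, and by the fraction of their demand in each color. Round all these numbers down to multiples of $\eta$.
4. Leave classes with fewer than $1/\eta$ members unchanged. In every other class, of total demand $W'$, keep only a child $a$ of least demand. Multiply all demands and opening costs in its subtree by $\lambda=\lfloor W'/W_a\rfloor\ge1$.

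Step 4 multiplies $T_a$ and $\Delta_a$ by $\lambda$.

These steps do not change the minimum in (7). A distribution uses at most $2t$ children. If it gives $q_a$ to an unmarked child $a$, then one of the $2t$ children marked for $(x,q_a)$ is unused and is no more expensive. So the minimum is attained on marked children, and removing or scaling up the others cannot affect it.

In step 4, we have $0\le W'-\lambda W_a<W_a\le\eta W'$. The classifying numbers lie in $[0,1]$ and agree within $\eta$ in each class. Hence the first sum in (7) changes by at most $2\eta RW_u$, and the demand of each color changes by at most $2\eta W_u$. The total demand does not increase.

When $u$ is processed, its ancestors have not yet been processed. Their tables are minima of sums, so each entry of the root table also changes by at most $2\eta RW_u$. Nodes of equal depth have disjoint subtrees, and there are at most $t+1$ depths. The total change is therefore at most $2(t+1)\eta RW_Q\le\sigma W_Q$ for a table entry, and $2t(t+1)\eta W_Q=W_Q/M$ for the colors.

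Every node keeps a constant number of children, so $O(1)$ items remain. Each is scaled at most $t+1$ times, by factors of at most $W_Q$. ∎

### A.4 Division into pieces

We use two known results, both with linear-time algorithms.

- A tree with $k$ vertices and maximum degree at most 3 can be partitioned into $O(k/m+1)$ subtrees, each with at most $m$ vertices and at most three leaving tree edges [21].
- In a planar graph with nonnegative vertex weights and vertex costs $m_x$, one can remove vertices of total cost $O\big(\sqrt{\sum_xm_x^2}\big)$ so that the rest splits into two nonadjacent sides, each with at most $2/3$ of the total weight [15].

*Proof of Lemma 2.6.* First suppose that each given tree $a$ has a weight $\omega_a>0$, scaled so that $\sum_a\omega_a=N/r$. We construct a partition with the first two properties that cuts $k_a$ edges of tree $a$, where
$$\sum_a\omega_ak_a\le K\sum_a\omega_a,\qquad K=O(\log n).\tag{8}$$
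If no trees are given, this one partition suffices.

Put $m_a=\min\{r,\lceil\omega_a\rceil\}$. Use the first result to split tree $a$ into $O(r/m_a)$ *parts* of at most $m_a$ vertices. If $m_a=r$, keep the tree as a single part. Give each of its parts $x$ the cost $m_x=m_a$. Every vertex outside the trees is a part of cost 1.

Parts of cost 1 contribute at most $N$ to $\sum_xm_x^2$. A tree with $m_a\ge2$ contributes $O(rm_a)=O(r\omega_a)$. So $\sum_xm_x^2=O(N)$.

Contract the parts. We split the resulting planar graph into *regions* in rounds, using the measure
$$\mu(x)=\frac{m_x^2}{r}+\frac{\text{number of cut edges incident to }x}{\log_2n}.$$
Let $C$ be a sufficiently large constant. In each round, apply the separator theorem, with weights $\mu$, to every region $X$ with $\mu(X)>Cr$. The separator costs $O(\sqrt{r\mu(X)})\le\mu(X)/36$. Make each of its parts a piece and cut the edges leaving it. The two sides become new regions.

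At most $\mu(X)/12$ edges are newly cut. Each side therefore has measure at most $3\mu(X)/4$, so there are $O(\log n)$ rounds. The total measure of the regions grows by a factor of at most $1+1/\log_2n$ per round, so it stays $O(N/r)$. Hence all separators together cost $O((N/r)\log n)$.

The remaining pieces are the connected components of the final regions. Since $\mu\le Cr$ there, each has at most $Cr^2$ vertices and $Cr\log_2n$ leaving edges. A separator part $x$ has at most $m_x\le r$ vertices and $3m_x$ leaving edges. It cuts no edge of its tree if $m_x=r$, and otherwise at most three, each of weight $\omega_a\le m_x$. This proves the first two properties and (8).

To obtain a guarantee for every tree, we use multiplicative weights. Construct $r$ partitions in turn. For each, choose $\omega_a$ proportional to $\exp(c_a/r)$, where $c_a$ is the sum of $k_a$ over the previous partitions.

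Since $k_a\le r$ and $e^x\le1+2x$ on $[0,1]$, inequality (8) shows that $\sum_a\exp(c_a/r)$ grows by a factor of at most $1+2K/r$ each time. It starts at no more than $N$. At the end, every tree therefore has $c_a/r\le\ln N+2K$.

Return one of the $r$ partitions uniformly at random. Tree $a$ meets at most $k_a+1$ pieces, which is $O(\log n)$ in expectation. ∎

## B Missing proofs from Section 3

*Proof of Lemma 3.2.* Let $y^*$ denote the new labels.

*The value.* Consider an old piece $P'$ and its replacement $P$. From any $v\in P'$, follow a descending path until it reaches a sink or the boundary. This shows that $\gamma^{P'}_{S'\cap P',y}(v)\le y_v$. So $P'$ contributes at least $\operatorname{cost}_{P'}(S'\cap P',y)$ to the old value. The contribution of $P$ to the new value is
$$\operatorname{cost}_P(S,\alpha y)\le\alpha\operatorname{cost}_P(S,y)\le\alpha^2\operatorname{cost}_{P'}(S'\cap P',y).$$
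The rest of the value grows by a factor of at most $\alpha$.

*Descending paths.* Call a vertex *shared* if it is a boundary vertex or lies outside all the pieces. Shared vertices belong to both instances and satisfy $y_u^*\le\alpha y_u$. Call such a vertex *tight* if equality holds. All vertices outside the pieces are tight.

Inside a new piece, $y^*$ is 1-Lipschitz. Hence any path there from $u$ to $v$ of length at most $y_u^*-y_v^*$ descends. By the definition of $\gamma_{S,\alpha y}$, every vertex of the piece therefore descends to a sink or to a tight boundary vertex. If $\gamma_S(u)\le y_u^*$, then $u$ descends to a sink.

It remains to show that every tight vertex $u$ descends to a sink. Choose an old descending path from $u$ to a sink with as few edges as possible. We use induction on $y_u^*$, breaking ties by the number of edges of this path.

If $u$ is an old sink outside the pieces, it is still a sink. If the old path lies entirely in one piece, the simulation gives $\gamma_S(u)\le\alpha y_u=y_u^*$, and we are done.

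Otherwise, let $v$ be the next shared vertex on the old path. The segment from $u$ to $v$ is either a single edge outside the pieces or a path between boundary vertices of one piece. Its length is at most $y_u-y_v$. The new instance contains the same edge, or a path inside the new piece, of length at most
$$\alpha(y_u-y_v)\le y_u^*-y_v^*.$$
So $u$ descends to $v$. If $v$ is tight, it precedes $u$ in the induction. If not, then $y_v^*<\alpha y_v\le y_u^*$, and $v$ descends to a sink or to a tight vertex with label smaller than $y_u^*$. In either case, $u$ descends to a sink. ∎
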